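\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title{Three-fold branched covers of the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed simply connected smooth four-manifold is homeomorphic to a three-fold cover of $S^4$ branched along a locally flat surface if and only if it is non-spin or its signature is divisible by $32$. In particular, the K3 surface is a three-fold cover of $S^4$ only if the branching set is allowed to be singular. This answers a question of Blair, Cahn, Kjuchukova and Meier.

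For arbitrary fundamental groups and arbitrary branching sets, we define an invariant with values in the Koszul homology of the Alexander module. It vanishes exactly when the manifold becomes a three-fold cover of $S^4$ after connected sum with copies of $\CP$ and $\CPb$. There is no bound on the number of copies needed.
\end{abstract}
\maketitle
MSC classes: 57M12 (Primary), 57K40 and 57K45 (Secondary).

\section{Introduction}

Which four-manifolds are three-fold branched covers of the four-sphere? One dimension lower there is no restriction. By a theorem of Hilden~\cite{Hilden}, Hirsch~\cite{Hirsch} and Montesinos~\cite{Mon74}, every closed oriented three-manifold is an irregular three-fold cover of $S^3$ branched along a knot. In dimension four, general existence theorems begin in degree four. Every closed oriented smooth four-manifold is a simple four-fold cover of $S^4$ branched along an immersed surface~\cite{Pier}, and a simple five-fold cover branched along an embedded one~\cite{IP}. See~\cite{BPZ} for other bases.

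Much less is known in degree three. Berstein and Edmonds~\cite{BE78} showed that the product of any four rational cohomology classes of degree one must vanish, which excludes $T^4$. Kjuchukova~\cite{Kju} and Cahn and Kjuchukova~\cite{CK} proposed to extend the three-dimensional theorem by allowing cone singularities on the branching set, and they constructed many such covers. Blair, Cahn, Kjuchukova and Meier~\cite{BCKM} then proved that a closed four-manifold without 1-handles is an irregular three-fold cover of $S^4$ whose branching surface has one singular point. They asked whether this point can be removed.

Our first theorem determines, up to homeomorphism, the simply connected smooth four-manifolds which need no singularity. Our second main result treats all fundamental groups and all branching sets, up to connected sum with simply connected manifolds.

Four-manifolds are closed, connected and oriented unless we say otherwise. Surfaces may be disconnected or non-orientable. We write $\sigma$ for the signature, $\ks$ for the Kirby--Siebenmann invariant and $e(F)$ for the normal Euler number of a surface $F$.

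\begin{defn}\label{covers}
A {\it three-fold cover} of $S^4$ is a finite-to-one continuous map $f\colon Y\to S^4$ of degree three whose local degree is positive at every point. A branched cover of any degree is {\it nonsingular} if it is the completion of a covering of the complement of a locally flat closed surface. It is {\it simple} if every meridian of the branching set acts on the sheets as a transposition.
\end{defn}

The first notion includes all PL branched covers of degree three, and the three-fold singular covers of~\cite{CK}. A connected simple cover of degree three is the same thing as an irregular dihedral three-fold cover.

\begin{thm}\label{main}
Let $Y$ be a simply connected topological four-manifold whose intersection form is indefinite or diagonalizable. The following are equivalent.
\begin{enumerate}
\item $Y$ is a nonsingular three-fold cover of $S^4$.
\item $Y$ is a nonsingular simple three-fold cover of $S^4$.
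\item $\ks(Y)=0$ and, if $Y$ is spin, $\sigma(Y)\equiv 0 \pmod{32}$.
\end{enumerate}
If $Y$ is smooth, they are also equivalent to the following.
\begin{enumerate}
\item[(4)] For all large $k$, the manifold $Y\# k(S^2\times S^2)$ is diffeomorphic to a simple three-fold cover of $S^4$ branched along a smooth surface.
\end{enumerate}
\end{thm}

By Donaldson's theorem~\cite{Don}, the hypothesis on the intersection form holds for every smooth $Y$. The modulus in (3) is twice the one in Rokhlin's theorem. The necessity of (3) does not depend on the fundamental group, and it persists in degree four.

\begin{thm}\label{thirtytwo}
Let $Y$ be a nonsingular branched cover of $S^4$ which either has degree three or is simple of degree four. Then $\ks(Y)=0$. If $Y$ is spin, then $\sigma(Y)\equiv 0\pmod{32}$.
\end{thm}

The analogous fact in degree two is that a spin double cover of $S^4$ has an orientable branching surface~\cite{Nagami}, and hence signature zero. The K3 surface is spin and has signature $-16$, so we obtain the following.

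\begin{cor}\label{K3}
No manifold homeomorphic to the K3 surface is a nonsingular three-fold cover of $S^4$, or a nonsingular simple four-fold cover of $S^4$.
\end{cor}

The K3 surface can be built without 1-handles. Thus the singular point in~\cite{BCKM} cannot always be removed. The corollary also shows that the fifth sheet in~\cite{IP} is needed even for simply connected manifolds.

Now let $\pi=\pi_1(Y)$ be arbitrary. In Section~\ref{kappa} we construct a natural homomorphism $\kappa$ from $H_4(\pi;\Z)$ to the fourth Koszul homology group of the Alexander module of $\pi$. We write $\kappa(Y)$ for its value on the image of the fundamental class.

\begin{thm}\label{stable}
For a smooth four-manifold $Y$, the following are equivalent.
\begin{enumerate}
\item $Y\# P$ is a three-fold cover of $S^4$ for some simply connected four-manifold $P$.
\item $\kappa(Y)=0$.
\item For all large $k$, the manifold $Y\# k(\CP\#\CPb)$ is diffeomorphic to a simple three-fold cover of $S^4$ branched along a connected surface which is smooth except for cones on trefoils.
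\end{enumerate}
If $H_1(Y;\Z/3)=0$, the surface in (3) can be taken to be smooth everywhere.
\end{thm}

The next corollary evaluates the obstruction in two cases. Its second part is an integral form of the Berstein--Edmonds condition.

\begin{cor}\label{compute}
Let $Y$ be a four-manifold.
\begin{enumerate}
\item If $H_1(Y;\Z)$ is generated by three elements, then $\kappa(Y)=0$.
\item If $\kappa(Y)=0$, then $6abcd=0$ for all $m\geq 2$ and all $a,b,c,d\in H^1(Y;\Z/m)$. The converse holds if $\pi_1(Y)$ is abelian.
\end{enumerate}
\end{cor}

The stabilization in Theorem~\ref{stable} cannot be omitted, and it cannot be bounded.

\begin{thm}\label{unstable}
For every $n$ there is a smooth four-manifold $Y$ with $\kappa(Y)=0$ such that $Y\#P$ is not a three-fold cover of $S^4$ for any simply connected $P$ with $b_2(P)<n$.
\end{thm}

Two questions remain open. First, Theorem~\ref{main} does not treat definite forms which are not diagonalizable. Second, we control the diffeomorphism type of a cover only after stabilization. In particular, we do not decide whether every simply connected smooth four-manifold is diffeomorphic to a singular three-fold cover of $S^4$, which is also asked in~\cite{BCKM}.

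\section{Spin structures and the signature of a branched cover}\label{spin}

Let $f\colon Y\to X$ be a $d$-fold branched cover of smooth four-manifolds with smooth branching surface. Let $A_m\subset Y$ be the surface on which $f$ has local degree $m\geq2$. Viro's formula~\cite{Viro} states that
\begin{equation}\label{viro}
\sigma(Y)=d\,\sigma(X)-\sum_m \frac{m^2-1}{3}\,e(A_m).
\end{equation}
When $Y$ is spin, we will express this sum in terms of the Pontryagin number of a rank three bundle over $X$. The bundle is obtained by pushing the spin structure forward, much as Serre does for covers of Riemann surfaces~\cite{Serre}.

\subsection{Flat bundles on the complement of a surface}
The following lemma is a version, for possibly non-orientable surfaces, of the Chern--Weil formula of Kronheimer and Mrowka~\cite{KM}.

\begin{lem}\label{chernweil}
Let $F\subset X$ be a smooth surface with components $F_i$, and let $V$ be a flat $SO(3)$-bundle over $X-F$. Suppose that the holonomy of a meridian of $F_i$ is a rotation by $2\pi\theta_i$, where $0<\theta_i<\frac12$. Then $V$ extends to a bundle $\bar V$ over $X$ with $p_1(\bar V)[X]=\sum_i\theta_i^2\,e(F_i)$.
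\end{lem}

\begin{proof}
Work in a tubular neighborhood of $F_i$ and put $\theta=\theta_i$. A local orientation of the normal bundle orients the meridians. Let $J$ be the unit infinitesimal rotation of $V$ for which the holonomy of the oriented meridian is $\exp(2\pi\theta J)$. It is unique because $0<\theta<\frac12$. It is parallel, and it changes sign with the local orientation. So does the angular form $\eta$ of a metric connection on the normal bundle. Hence $\eta J$ is globally defined.

Let $\beta$ be a radial cut-off function equal to $1$ near $F_i$, and add $\theta\beta\eta J$ to the flat connection. Near $F_i$ the new connection has trivial holonomy in each punctured normal disk, and its curvature $\theta\,d\eta\,J$ is horizontal. The bundle and the connection are therefore pulled back from $F_i$ there, so both extend across $F_i$.

The curvature is $\theta\, d(\beta\eta)J$, and $\omega=-\frac1{2\pi}d(\beta\eta)$ is a Thom form of $F_i$ with twisted coefficients. The first Pontryagin form is thus $\theta^2\,\omega\wedge\omega$, whose integral is $\theta^2e(F_i)$.
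\end{proof}

\subsection{The bundle arising from a spin cover}

\begin{proof}[Proof of Theorem~\ref{thirtytwo}]
Let $d$ be the degree and $F$ the branching surface, with any components of trivial monodromy discarded. We first pass to the smooth category. The surface $F$ has a normal disk bundle~\cite[\S 9.3]{FQ}, which is smoothable. By additivity, the exterior of $F$ has $\ks=0$. It therefore becomes smoothable after connected sum with some number $r$ of copies of $S^2\times S^2$~\cite[\S 8.6]{FQ}. We obtain a smooth pair $(X,F)$, with $X$ homeomorphic to $\#r(S^2\times S^2)$, and a smooth branched cover $f\colon Y'\to X$ with $Y'$ homeomorphic to $Y\# dr(S^2\times S^2)$. In particular, $\ks(Y)=0$.

Suppose that $Y$, and hence $Y'$, is spin. On $Y'-f^{-1}(F)$, a spin structure of $Y'$ and the pull-back of the spin structure of $X$ differ by a class $\alpha\in H^1(Y'-f^{-1}(F);\Z/2)$. The derivative of $z\mapsto z^m$ has winding number $m-1$. So $\alpha$ takes the value $m-1$ on a meridian of a component of $f^{-1}(F)$ of local degree $m$.

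Let $\ell$ be the flat real line bundle with holonomy $(-1)^\alpha$. Let $V$ be the flat bundle over $X-F$ whose fiber at $x$ is the orthogonal sum of the fibers of $\ell$ over $f^{-1}(x)$. A meridian acts on $V$ by a signed permutation in which each $m$-cycle has $m$-th power $(-1)^{m-1}$. Thus a fixed sheet contributes the identity, a transposition contributes a quarter turn in a plane, and a $3$-cycle contributes a rotation by $2\pi/3$. Meridians generate $\pi_1(X-F)$, so $V$ is an $SO(d)$-bundle.

Suppose $d=3$. Let $F^{(2)}$ and $F^{(3)}$ be the parts of $F$ with monodromy of order two and three. Since $e(A_m)=e(F^{(m)})/m$, Lemma~\ref{chernweil} and Equation~\ref{viro} give
\begin{equation}\label{pone}
p_1(\bar V)[X]=\frac{e(F^{(2)})}{16}+\frac{e(F^{(3)})}{9}=-\frac{\sigma(Y)}{8}.
\end{equation}
If the cover is simple of degree four, replace $V$ by its bundle of self-dual two-forms. A quarter turn in a plane of $\R^4$ acts on the self-dual forms by a quarter turn. So Equation~\ref{pone} holds again, with $F^{(2)}=F$.

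The group $H_2(X)$ is generated by spheres in $X-F$, and a flat bundle over a sphere is trivial. Hence $w_2(\bar V)=0$, and $\bar V$ is the adjoint bundle of an $SU(2)$-bundle. It follows that $p_1(\bar V)=-4c_2$ is divisible by $4$, and that $\sigma(Y)$ is divisible by $32$.
\end{proof}

\section{Octahedral surfaces and their coverings}\label{octa}

For a simple three-fold cover, the holonomy of the bundle $V$ above lies in the rotation group of the octahedron. In this section we reverse the construction, and produce spin covers from surfaces whose group is the binary octahedral group.

\subsection{Three operations on the branching set}\label{ops}
Let $Y\to X$ be a simple three-fold cover branched along $F$. We use the following standard operations at smooth points of $F$ or away from $F$; compare~\cite{Mon78,Boyle}.

{\it Split spheres.} Adding a small unknotted sphere with monodromy $(ij)$ performs a 0-surgery on $Y$ which joins sheets $i$ and $j$.

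{\it Connected sums.} The double cover of $S^4$ along an unknotted torus is $S^2\times S^2$. Along the two unknotted projective planes it is $\CP$ and $\CPb$. Taking the connected sum of $F$ with one of these surfaces adds the corresponding summand to $Y$.

{\it Tubes.} By a {\it meridian} we mean an element of $\pi_1(X-F)$ which follows a path to a normal circle of $F$, goes around it in either direction, and returns. The paths of two meridians $m,m'$ form an arc with ends on $F$, which we may take to be embedded. A ball around the arc meets $F$ in two trivial disks. Replace them by an unknotted annulus with the same boundary. The complement of the annulus in the ball has group $\Z$, and the annulus can be chosen to induce either relative orientation on its boundary circles. By van Kampen's theorem, one choice adds exactly the relation $m=m'$ to $\pi_1(X-F)$. The number $e(F)$ does not change.

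If $m$ and $m'$ have the same monodromy, the cover extends over the new surface. Over the ball, $(S^1\times B^3)\sqcup B^4$ is replaced by $(D^2\times S^2)\sqcup B^4$. So $Y$ changes by surgery on the circle which lies over the arc.

\subsection{Octahedral surfaces}
Let $G$ be the binary octahedral group, a group of $48$ unit quaternions, and put $t=(1+\mathbf i)/\sqrt2$. We record some standard facts.
\begin{itemize}
\item The conjugacy class of $t$ consists of the six elements $(1\pm\mathbf i)/\sqrt2$, $(1\pm\mathbf j)/\sqrt2$ and $(1\pm\mathbf k)/\sqrt2$. It is closed under inversion and generates $G$.
\item The centralizer of $t$ is $\langle t\rangle\cong\Z/8$. The normalizer of $\langle t\rangle$ is $Q=\langle t,\mathbf j\rangle$, of order $16$.
\item $G$ has a presentation with two relators. Moreover, $H_1(G)=\Z/2$ and $H_2(G)=0$.
\item Every element is conjugate to its inverse, and the irreducible characters have degree at most $4$. The algebra $\Q G$ is the product of five matrix algebras over $\Q$, of orthogonal type, and two matrix algebras over totally definite quaternion algebras.
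\end{itemize}

\begin{defn}
A connected non-orientable surface $F$ in a simply connected four-manifold $X$ is {\it octahedral} if $\pi_1(X-F)\cong G$ by an isomorphism which takes a meridian to $t$.
\end{defn}

The group $G$ permutes the axes $\R\mathbf i$, $\R\mathbf j$ and $\R\mathbf k$ by conjugation, and $t$ acts as a transposition. An octahedral surface therefore determines a simple three-fold cover.

\begin{lem}\label{octcover}
Let $F$ be a smooth octahedral surface in a spin manifold $X$ of signature zero. The associated cover $Y$ is simply connected and spin, with $\sigma(Y)=-e(F)/2$ and $\chi(Y)=3\chi(X)-\chi(F)$.
\end{lem}

\begin{proof}
The unbranched part of $Y$ has fundamental group $Q$, the stabilizer of $\R\mathbf i$. The preimage of $F$ has one component of local degree one, with meridian $t$. It has one component of local degree two, with meridian $((1+\mathbf j)/\sqrt2)^2=\mathbf j$. These generate $Q$, so $Y$ is simply connected.

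The action of $Q$ on $\R\mathbf i$ defines a mod $2$ class which is $0$ on $t$ and $1$ on $\mathbf j$. If we change the pulled-back spin structure by this class, it extends over both components. The formulas follow from Equation~\ref{viro} and a count of cells.
\end{proof}

\subsection{Existence of octahedral surfaces}
We use a classifying space for branched covers, in the manner of Brand~\cite{Brand} and Hilden and Little~\cite{HL}. The same space appears as a 2-adic model of $BS^3$ in the work of Dwyer, Miller and Wilkerson~\cite{DMW}.

\begin{prop}\label{exist}
Every multiple of $64$ is the normal Euler number of a smooth octahedral surface in $S^4$.
\end{prop}

\begin{proof}
Let $N=S^1\cup\mathbf jS^1\subset S^3$. The action of $N$ on the circle $N/Q$ is linear: $z\in S^1$ acts by $z^8$, and $\mathbf j$ acts by a reflection. So $BQ\to BN$ is the circle bundle of a plane bundle $\xi$. Attach the disk bundle of $\xi$ to $BG$ along the map $BQ\to BG$, and call the result $B$. The circle fiber represents $t^{\pm1}$ and $\pi_1(BQ)\to\pi_1(BN)$ is onto, so $B$ is simply connected.

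The bundle $BN\to BS^3$ has fiber $S^3/N=\mathbb{RP}^2$, so the inclusion $\mathbb{RP}^2\to BN$ is 3-connected. The restriction of $\xi$ to $\mathbb{RP}^2$ is non-orientable. Its pull-back to $S^2$ is the eighth power of the Hopf bundle, so its twisted Euler number is $\pm4$. The twisted Thom isomorphism gives
$$H_2(B,BG)=\Z/2,\qquad H_4(B,BG)=\Z.$$
The second group is generated by the class $u$ of the disk bundle over $\mathbb{RP}^2$.

The boundary map $H_2(B,BG)\to H_1(G)=\Z/2$ is onto, and hence injective. Since $H_2(G)=0$, it follows that $H_2(B)=0$. So $B$ is 2-connected, and the Hurewicz map $\pi_4(B)\to H_4(B)$ is onto. The boundary of $u$ comes from $H_3(Q)$, which is annihilated by $16$. Hence, for every integer $k$, some map $S^4\to B$ represents $16ku$.

Make this map transverse to the zero section of $\xi$. The preimage of the zero section is a smooth surface $F$. The number $e(F)$ is the value of the square of the Thom class on $16ku$, which is $\pm64k$. The complement of $F$ maps to $BG$. This gives $\rho\colon\pi_1(S^4-F)\to G$, which takes meridians to conjugates of $t$. After adding split unknotted spheres, we may assume that $\rho$ is onto.

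Let $\Gamma$ be the quotient of $\pi_1(S^4-F)$ in which any two meridians with the same image under $\rho$ are identified. The meridians give six generators of $\Gamma$, which map bijectively to the conjugates of $t$. The kernel $C$ of $\Gamma\to G$ fixes them under conjugation, so it is central. The six generators are conjugate to one another and to their inverses, so $H_1(\Gamma)\to H_1(G)$ is an isomorphism. The exact sequence
$$H_2(G)\to C\to H_1(\Gamma)\to H_1(G)$$
now shows that $\Gamma=G$. Finitely many of the identifications suffice, because $\ker\rho$ is finitely generated. Realize them by tubes. The resulting surface has group $G$ and the same Euler number. It is connected and non-orientable by Alexander duality, since $H_1(G)=\Z/2$.
\end{proof}

\section{Simply connected three-fold covers of $S^4$}\label{sc}

Proposition~\ref{exist} gives no control over the genus of the surface. To gain control we lower the genus at the cost of stabilizing the base, and then remove different copies of $S^2\times S^2$ by topological surgery. Lee and Wilczy\'nski~\cite{LW} used this strategy for surfaces with cyclic group.

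\begin{prop}\label{small}
Let $\sigma$ be a non-zero multiple of $32$, and let $n\geq|\sigma|+2$ be even. There is a locally flat octahedral surface in $S^4$ whose three-fold cover is simply connected and spin, with signature $\sigma$ and second Betti number $n$.
\end{prop}

\begin{proof}
{\it Step 1: a surface of the right genus in a larger manifold.} We find a smooth octahedral surface $F$ in $X=\#r(S^2\times S^2)$, for some $r\geq3$, with
$$e(F)=-2\sigma,\qquad\chi(F)=4-n.$$
Start with a surface from Proposition~\ref{exist}. Its Euler characteristic is even, since its cover is spin. If it exceeds $4-n$, take connected sums with unknotted tori.

If $\chi(F)<4-n$, choose a once-punctured orientable surface $\Sigma\subset F$ of genus two with non-orientable complement. Trivialize the normal bundle over $\Sigma$. The fundamental group of the push-off of $\Sigma$ maps to the centralizer $\langle t\rangle$ of the meridian. By changing the trivialization, we make this map trivial. The trivialization and the spin structure of $X$ induce a spin structure on $\Sigma$. Since the genus is two, there is a non-separating simple closed curve in $\Sigma$ on which this spin structure bounds.

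Perform surgery on this framed curve, replacing $(S^1\times B^3,S^1\times B^1)$ by $(D^2\times S^2,D^2\times S^0)$. The ambient manifold remains spin, so it gains a summand $S^2\times S^2$. The group of the complement is unchanged, because the push-off of the curve is trivial in $G$. The surface remains connected and non-orientable. The number $e(F)$ is a cobordism invariant of the pair, and $\chi(F)$ increases by two. Repeat this as often as needed. Finally, add copies of $S^2\times S^2$ away from $F$ to ensure $r\geq3$.

Let $E$ be the exterior of $F$, so that $\chi(E)=2r+n-2$. Let $\lambda$ be the $\Z G$-valued intersection form on $\pi_2(E)$, and let $M$ be the quotient of $\pi_2(E)$ by the radical of $\lambda$. Let $\Hyp$ be the hyperbolic form on $(\Z G)^{2r}$, with standard basis $x_i,y_i$. A subscript $p$ denotes the tensor product with the $p$-adic integers $\Z_p$. In the next three steps we show that $\Hyp$ embeds isometrically in $M$.

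{\it Step 2: $\Hyp_p$ embeds in $M_p$ for every prime $p$.} For every $G$-module $S$ there is the Hopf exact sequence
\begin{equation}\label{hopf}
\pi_2(E)\otimes_{\Z G}S\to H_2(E;S)\to H_2(G;S)\to0.
\end{equation}
Since $E$ is spin, the pull-back of $\lambda$ to a free module mapping onto $\pi_2(E)$ has the form $\psi+\psi^*$. So it is a quadratic form in the sense of Wall. Two nonsingular quadratic forms over $\Z_pG$ are isomorphic if their reductions modulo the Jacobson radical are~\cite{WallIII}. It therefore suffices to find $r$ hyperbolic planes modulo the radical, since any lifts of their basis vectors will then span a copy of $\Hyp_p$.

Modulo its radical, $\Z_pG$ is a product of algebras $\mathrm{End}_k(S)$. Here $k$ is a finite field and $S$ is an absolutely simple $kG$-module, of dimension $d\leq4$. Each $S$ is self-dual, because every element of $G$ is conjugate to its inverse. By Morita equivalence, the corresponding part of our form is a quadratic or alternating form over $k$. Its bilinear form is pulled back from the intersection form of $H_2(E;S)$ along the first map in~\eqref{hopf}. We need it to contain $rd$ hyperbolic planes.

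First let $S$ be trivial. The map $\pi_2(E)\to H_2(E)$ is onto, since $H_2(G)=0$. The map $H_2(E)\to H_2(X)$ is onto, since $H_2(X,E)=\Z/2$ maps isomorphically to $H_1(E)$. So we can lift a hyperbolic basis of $H_2(X)$.

Now let $S$ be non-trivial. Then $H_0(E;S)=H_4(E;S)=0$, so $\dim H_2(E;S)\geq d(2r+n-2)$. The radical of the intersection form is the image of $H_2(\partial E;S)$. The element $t$ acts non-trivially on $S$, so both homology groups of a meridian circle with coefficients in $S$ have dimension at most $d-1$. The surface $F$ has a cell structure with $n-2$ edges and one face. The spectral sequence of the circle bundle $\partial E\to F$ then gives
$$\dim H_2(\partial E;S)\leq(d-1)(n-1).$$
So the intersection form of $H_2(E;S)$ has rank at least $2rd+n-1-d$.

As $G$ has two relators, $\dim H_2(G;S)\leq2d$. Restricting the form to the image of $\pi_2(E)\otimes S$ therefore lowers its rank by at most $4d$. Since $n\geq34$, the remaining rank is at least $2rd+13$. A nonsingular anisotropic form over a finite field has dimension at most two, so we obtain the required planes.

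{\it Step 3: $\Hyp\otimes\R$ embeds in $M\otimes\R$.} Let $\rho$ be an irreducible complex representation of $G$, of degree $d$ and with character $\chi_\rho$. We must show that $\rho$ occurs at least $rd$ times in each of the positive and negative parts of $M\otimes\C$. For trivial $\rho$ this holds because $\pi_2(E)\to H_2(X)$ is onto, so assume that $\rho$ is non-trivial. Write the eigenvalues of $\rho(t)$ as $e^{2\pi ia/8}$ with $0\leq a\leq7$, and let $m\geq1$ be the number of them which differ from $1$.

Let $\hat X$ be the regular branched cover of $X$ with group $G$. It is simply connected. Since $F$ is non-orientable, the image of $\pi_1(\partial E)$ in $G$ is $Q$. So the preimage of $F$ has three components $\hat F_i$. Each is the orientation cover of $F$ and has self-intersection $2e(F)/8=-\sigma/2\neq0$. The space $M\otimes\C$ is the orthogonal complement of the classes $[\hat F_i]$ in $H_2(\hat X;\C)$.

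The multiplicity of $\rho$ in $H_2(\hat X;\C)$ is
$$b_\rho=d\chi(E)+(d-m)\chi(F)=2rd+2d+m(n-4).$$
In the $G$-signature theorem~\cite{AS}, a fixed surface with normal rotation angle $\phi$ contributes its self-intersection times $\csc^2(\phi/2)$. Each $\hat F_i$ is fixed by one conjugate of $\langle t\rangle$, and there are no other fixed points. Since $\sigma(X)=0$, the signature of the multiplicity space of $\rho$ is
$$\sigma_\rho=\frac{3}{48}\cdot\frac{\sigma}{2}\sum_{k=1}^7\bigl(d-\chi_\rho(t^k)\bigr)\csc^2\frac{\pi k}{8}=\frac{\sigma}{16}\sum_a a(8-a).$$
Thus $|\sigma_\rho|\leq m|\sigma|\leq m(n-2)$, and so $\frac12(b_\rho-|\sigma_\rho|)\geq rd+d-m$. The span of the $[\hat F_i]$ is generated as a $G$-module by a vector fixed by $t$, so it contains $\rho$ at most $d-m$ times. This proves the claim.

We also see that each non-trivial $\rho$ has multiplicity at least $2rd+3$ in $M\otimes\C$.

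{\it Step 4: $\Hyp$ embeds in $M$.} This is Kneser's argument for representations by indefinite lattices. Over the simple factors of $\Q G$, Hermitian forms correspond to quadratic forms over $\Q$ or to quaternionic Hermitian forms. The Hasse principle holds for the Witt index of both kinds~\cite[Chapters 6 and 10]{Sch}. By Steps 2 and 3 there is an isometric embedding $\iota\colon\Hyp\otimes\Q\to M\otimes\Q$. Let $U$ be the orthogonal complement of its image. In the four non-trivial orthogonal factors, $U$ has dimension at least three. In the trivial factor $U$ is zero, and there we choose $\iota$ to carry the standard lattice onto $H_2(X;\Z)$.

Let $\mathbf G$ be the simply connected cover of the identity component of the isometry group of $M\otimes\Q$. It is a product of spin groups and quaternionic unitary groups, all isotropic. Put
$$\Omega_p=\{g\in\mathbf G(\Q_p): g\,\iota(\Hyp_p)\subset M_p\}.$$
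This set is open. For almost all $p$ it contains the stabilizer of $M_p$.

We claim that $\Omega_p$ is never empty. By Step 2 and Witt's theorem, some isometry $g_p$ of $M\otimes\Q_p$ carries $\iota(\Hyp_p)$ into $M_p$. It lifts to $\mathbf G(\Q_p)$ if it has determinant one and trivial spinor norm in each orthogonal factor.

In the trivial factor, $g_p$ preserves the even unimodular lattice $H_2(X;\Z_p)$, whose proper isometries have units as spinor norms. We correct this factor by precomposing with the isometries $x_1\leftrightarrow y_1$ and $(x_1,y_1)\mapsto(vx_1,v^{-1}y_1)$ of $\iota(\Hyp_p)$, where $v\in\Z_p^\times$. We then correct the other orthogonal factors by precomposing with an isometry of $U\otimes\Q_p$. This is possible because in dimension at least three every determinant and spinor norm occurs~\cite[91:6]{OM}. The claim follows.

By strong approximation~\cite[Theorem 7.12]{PR}, $\mathbf G(\Q)$ is dense in the group of finite adelic points of $\mathbf G$. So some $g\in\mathbf G(\Q)$ lies in every $\Omega_p$. Then $g\,\iota(\Hyp)\subset M$.

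{\it Step 5: surgery.} Lift a hyperbolic basis of $g\,\iota(\Hyp)$ to $\pi_2(E)$. Freedman's hyperbolic embedding theorem~\cite[\S 2.1]{PRT} says that, in an oriented four-manifold with finite fundamental group, such a basis is realized by topological summands $S^2\times S^2$. So $X$ is homeomorphic to $X'\#r(S^2\times S^2)$, with $F$ an octahedral surface in $X'$. The manifold $X'$ is a homotopy sphere, and hence is homeomorphic to $S^4$~\cite{FQ}.

Let $Y'$ be the three-fold cover of $X'$. The cover of $X$ is $Y'\#3r(S^2\times S^2)$. By Lemma~\ref{octcover}, $Y'$ is simply connected and spin, with signature $\sigma$ and Euler characteristic $6-\chi(F)=n+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (2) implies (1). Theorem~\ref{thirtytwo} shows that each of (1) and (4) implies (3).

Assume (3). Suppose first that $Y$ is non-spin or has signature zero. By Freedman's classification~\cite[\S 10.1]{FQ}, $Y$ is homeomorphic to a possibly empty connected sum of copies of $\CP$, $\CPb$ and $S^2\times S^2$. Such a sum is the double cover of $S^4$ along a smooth unknotted surface. Give this surface the monodromy $(12)$, and add a split sphere with monodromy $(23)$. The resulting simple three-fold cover is $Y\#S^4$.

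In the remaining case the form of $Y$ is even and indefinite, and its signature is a non-zero multiple of $32$. Such a form is determined by its rank and signature. So $Y$ is homeomorphic to the cover given by Proposition~\ref{small}. This proves (2).

The connected sums above, together with Lemma~\ref{octcover} and Proposition~\ref{exist}, provide smooth simply connected covers of every type and signature allowed by (3). Smooth simply connected four-manifolds of the same type and signature become diffeomorphic after adding copies of $S^2\times S^2$~\cite{Wall64}. These copies can be added to a cover by Section~\ref{ops}. This proves (4).
\end{proof}

\section{Computing the stable obstruction}\label{kappa}

\subsection{Covers and symmetric products}
Let $\SP^nK$ be the $n$-fold symmetric product of a connected based complex $K$. Adding the base point includes $\SP^nK$ in $\SP^{n+1}K$, and the union is $\SP^\infty K$. We have $\pi_1(\SP^nK)=H_1(K)$ for $n\geq2$. By the Dold--Thom theorem~\cite{DT}, $\pi_4(\SP^\infty K)=H_4(K)$. As $\SP^\infty K$ is an H-space, we may ignore base points of maps into it.

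A three-fold cover $f\colon Y\to S^4$ defines a map
$$s_f\colon S^4\to\SP^3Y,\qquad s_f(x)=\sum_{f(y)=x}\deg_y(f)\,y.$$
This map is continuous by the additivity of local degrees. This point of view is due to Smith~\cite{Smith}.

\begin{lem}\label{class}
Let $f\colon Y\to S^4$ be a three-fold cover, with $Y$ possibly disconnected, and let $g\colon Y\to K$ be a map. Then $\SP^3(g)\circ s_f$ represents $g_*[Y]$ in $\pi_4(\SP^\infty K)=H_4(K)$.
\end{lem}

\begin{proof}
Let $Y_0$ be a component of $Y$, of degree $d$. Let $z\in H_4(Y_0)$ be the class of the corresponding map $S^4\to\SP^dY_0$. The composite of this map with $\SP^d(f)$ is $x\mapsto d\cdot x$. Hence $f_*z=d[S^4]=f_*[Y_0]$, and so $z=[Y_0]$. Now apply $g_*$ and sum over the components.
\end{proof}

\subsection{The Koszul complex of the Alexander module}
Let $\pi$ be a finitely generated group, and let $K$ be its nerve. Put $H=H_1(\pi)$ and $R=\Z[H]$, and let $I\subset R$ be the augmentation ideal. The {\it Alexander module} $A=H_1(K,*;R)$ is generated by symbols $dg$, for $g\in\pi$, subject to $d(gh)=dg+g\,dh$. It satisfies $A/IA=H$. The map $\partial\colon A\to R$ with $\partial(dg)=g-1$ has image $I$. It extends to a derivation $\partial$ of the exterior algebra $\ext^*_RA$, which is the Koszul complex. We write $\mathcal H(\pi)$ for the fourth homology group of this complex.

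\begin{prop}\label{relative}
There is a natural isomorphism $\pi_4(\SP^\infty K,\SP^3K)\cong\ext^4A/\partial\ext^5A$. The image of $\pi_4(\SP^\infty K)$ lies in the subgroup $\mathcal H(\pi)$.
\end{prop}

\begin{proof}
Let $\tilde K$ be the maximal abelian cover of $K$. Let $P_n$ be the quotient of $\tilde K^n$ by the permutations of the factors and by the kernel of the product map $H^n\to H$. Put $P_0=H$. The group $H$ acts freely on $P_n$ with quotient $\SP^nK$, so $P_n$ is the universal cover when $n\geq2$. The union $P_\infty$ is a simplicial commutative monoid.

The simplicial $R$-module $\Z[P_n]$ is $\mathrm{Sym}^n_R\,\Z[\tilde K]$. Hence
$$\Z[P_n]/\Z[P_{n-1}]=\mathrm{Sym}^n_RL,\qquad\text{where } L=\Z[\tilde K]/\Z[P_0].$$
The module $L$ is free in each degree, with $\pi_0L=0$ and $\pi_1L=A$. By Quillen's d\'ecalage theorem~\cite[I.4.3.2]{Ill}, the group $\pi_q\mathrm{Sym}^nL$ vanishes for $q<n$, and multiplication identifies $\pi_n\mathrm{Sym}^nL$ with $\ext^nA$.

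So $H_q(P_n,P_{n-1})=0$ for $q<n$, and $H_n(P_n,P_{n-1})=\ext^nA$. By the Leibniz rule, the boundary maps between these groups are the Koszul differentials. It follows that $H_q(P_\infty,P_3)=0$ for $q\leq3$, and that $H_4(P_\infty,P_3)=\ext^4A/\partial\ext^5A$. The relative Hurewicz theorem gives the isomorphism. A class which comes from $H_4(P_\infty)$ has zero boundary in $H_3(P_3,P_2)$, which proves the second statement.
\end{proof}

\begin{defn}
The homomorphism $\kappa\colon H_4(\pi)\to\mathcal H(\pi)$ is the map $\pi_4(\SP^\infty K)\to\pi_4(\SP^\infty K,\SP^3K)$. If $Y$ is a four-manifold and $c\colon Y\to K$ classifies its universal cover, then $\kappa(Y)=\kappa(c_*[Y])$.
\end{defn}

By exactness, $\kappa(z)=0$ if and only if $z$ is represented by a map $S^4\to\SP^3K$.

\subsection{Two calculations}
Multiplication by $\partial a$ on the Koszul complex is null-homotopic, through multiplication by $a$. So $I$ annihilates $\mathcal H(\pi)$, and this module can be studied by localizing at the maximal ideals $(p,I)$ of $R$.

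\begin{proof}[Proof of Corollary~\ref{compute}]
Suppose that $H$ is generated by three elements. By Nakayama's lemma, so is the localization of $A$ at each ideal $(p,I)$. Its fourth exterior power vanishes, so $\mathcal H(\pi)=0$. This proves (1).

For (2), naturality allows us to replace $\pi$ by its abelianization and $c_*[Y]$ by its image $z$. For abelian $\pi$ we have $A=I$. In $\partial(x_0\wedge\dots\wedge x_4)$ the last four terms cancel in pairs, leaving $x_0\,(x_1\wedge\dots\wedge x_4)$. Therefore
$$\ext^4A/\partial\ext^5A=\ext^4(I/I^2)=\ext^4\pi.$$

We first show that $\kappa(T^4)=\pm6$ in $\ext^4\Z^4=\Z$. Let $K=T^4$, and let $a,b,c,d$ be the standard basis of $H^1(K;\Q)$. For a class $x$ of positive degree, let $x_i$ be its pull-back to $K^n$ under the $i$-th projection. Let $[x]\in H^*(\SP^\infty K;\Q)$ be the class which pulls back to $\sum_ix_i$ for every $n$. Let $\Phi$ be the class which pulls back to the sum of the $a_ib_jc_kd_l$ over distinct indices. By inclusion and exclusion,
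$$\Phi=-6\,[abcd]+\text{products of classes of positive degree}.$$
So $\Phi$ takes the value $-6$ on the sphere representing $[T^4]$. On the other hand, $\Phi$ vanishes on $\SP^3K$, so it comes from a relative class. It takes the value $\pm1$ on the product of the four coordinate circles, which represents the generator of the relative group. Hence $\kappa(T^4)=\pm6$.

Now write $\pi$ as a sum of cyclic groups. By the K\"unneth theorem, $z=z'+\omega$. Here $z'$ is a sum of classes coming from subgroups with three generators, and $\omega\in\ext^4\pi$ is a sum of classes of four-tori. By the first paragraph of the proof, $\kappa(z')=0$. So $\kappa(z)=\pm6\omega$.

For classes in $H^1(\pi;\Z/m)$, the expression $6abcd$ is alternating, so it vanishes on $z'$. On $\ext^4\pi$ the products $abcd$ evaluate as determinants, and as $m$ varies they detect every non-zero element. Thus $6\omega=0$ if and only if all the classes $6abcd$ vanish on $z$.
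\end{proof}

\section{Proof of Theorem~\ref{stable} and the realization of maps by covers}\label{realize}

Call a simple branched cover {\it cuspidal} if its branching set is a surface which is smooth except for cones on trefoils, each with local monodromy group $S_3$. The simple three-fold cover of the trefoil is $S^3$. So the total space of a cuspidal cover is a PL manifold, and hence a smooth one. The trefoils enter because a three-colored link need not bound a smooth colored surface in the four-ball~\cite{KO}.

\subsection{From a map to a cover}
In this subsection, covers may be disconnected.

\begin{lem}\label{extend}
Let $1\leq q\leq4$. A simple cover of $S^{q-1}$ of degree at most three, with smooth branching set, extends to a simple cover of $D^q$. The extension has a smooth branching set if $q\leq3$, and it is cuspidal if $q=4$.
\end{lem}

\begin{proof}
The cases $q=1,2$ are clear. Let $q=3$. By the classical normal form for simple covers of $S^2$~\cite{BE79}, the branch points can be joined in pairs by disjoint arcs whose ends have equal monodromy. Push these arcs into $D^3$.

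For $q=4$, present the branching link as a closed braid. The braid preserves the monodromy of the cover over a transverse disk. By~\cite[Theorem B]{MP}, every such braid is a product of powers of half twists which also preserve this monodromy. In degree at most three, the factors are half twists $x^{\pm1}$ about arcs whose ends have equal monodromy, and cubes $x^{\pm3}$ about arcs whose ends have different monodromy. The factorization describes a braided surface in $D^4$ over whose complement the monodromy extends. The surface has one trefoil cone for each cube and is smooth elsewhere.
\end{proof}

\begin{prop}\label{hprinciple}
Let $K$ be a connected complex and let $s\colon S^4\to\SP^3K$ be a map. There are a cuspidal three-fold cover $f\colon Y'\to S^4$ and a map $g\colon Y'\to K$ such that $\SP^3(g)\circ s_f$ is homotopic to $s$.
\end{prop}

\begin{proof}
By compactness we may assume that $K$ is finite. We then replace it by a homotopy equivalent open subset of Euclidean space, with the supremum norm. Choose $\delta>0$ so that, for all $x$, the cubes of radius $5\delta$ about the points of $s(x)$ lie in $K$. Triangulate $S^4$ smoothly and so finely that, for $x$ and $x'$ in one simplex, the points of $s(x)$ and $s(x')$ can be matched with displacement less than $\delta$.

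Let $\Delta$ be a $q$-simplex with barycenter $b$. Consider the union of the open cubes of radius $(q+1)\delta$ about the three points of $s(b)$. Cubes which meet pairwise have a common point, so the components $U_i$ of this union are contractible. Suppose that $U_i$ contains $n_i$ of the three points, and put
$$W_\Delta=\prod_i\SP^{n_i}U_i\subset\SP^3K.$$
This set is open and contractible, and it contains $s(\Delta)$. If $\Delta'$ is a face of $\Delta$, each cube of $\Delta'$ lies in the matching cube of $\Delta$, so $W_{\Delta'}\subset W_\Delta$. Any two maps which carry each $\Delta$ into $W_\Delta$ are therefore homotopic, by induction over the skeleta. It suffices to construct $f$ and $g$ so that $\SP^3(g)\circ s_f$ has this property.

We construct them over a neighborhood of the $q$-skeleton, by induction on $q$. Near a vertex $v$, take the trivial cover and send its sheets to the points of $s(v)$.

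Now let $\Delta$ be a $q$-simplex with $q\geq1$. Choose a smooth disk $D$ in its interior, so large that $f$ and $g$ are defined over $\Delta-\operatorname{int}D$ and carry it into $W_\Delta$. After a small isotopy, the branching set is transverse to $\partial D$. Near $\partial D$, the cover is then a product in a suitable thin tubular neighborhood $D\times D^{4-q}$.

Over $\partial D$ the cover is a disjoint union of covers of degrees $n_i$, which $g$ maps into the sets $U_i$. Extend each of them over $D$ by Lemma~\ref{extend}. Extend $g$ to a map into $U_i$, which is possible because $U_i$ is contractible. Take the product with $D^{4-q}$, and glue it to the part of the old cover near $\Delta-\operatorname{int}D$. This completes the induction.
\end{proof}

\subsection{Correcting the fundamental group}

\begin{prop}\label{surgery}
Let $\pi$ be a finitely presented group with nerve $K$. Suppose that $z\in H_4(\pi)$ equals $g_*[Y']$ for a cuspidal three-fold cover $f\colon Y'\to S^4$ and a map $g\colon Y'\to K$. Then $f$ and $g$ can be chosen so that $Y'$ and the branching surface $F$ are connected, and $g$ is an isomorphism on fundamental groups. If $H_1(\pi;\Z/3)=0$, then $F$ can also be chosen smooth.
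\end{prop}

\begin{proof}
By adding split spheres and extending $g$ over the 0-surgeries, we make $Y'$ connected and $g$ surjective on fundamental groups. This does not change $g_*[Y']$.

Put $\pi'=\pi_1(Y')$. Join the base point of $Y'$ by paths to the three points over the base point of $S^4-F$. A loop in $S^4-F$ lifts to three paths in $Y'$. Recording their classes gives a homomorphism $\phi$ from $\pi_1(S^4-F)$ to the group of monomial $3\times3$ matrices with entries in $\pi'$. A meridian maps to a matrix $r_{ij}(h)$, which has $h$ in position $(i,j)$, $h^{-1}$ in position $(j,i)$, and $1$ in the remaining diagonal position. We choose the three paths so that $r_{12}(1)$ and $r_{23}(1)$ are images of meridians. The image of $\phi$ then contains the group $S_3$ of permutation matrices.

Let $T$ be the set of $h$ for which $r_{ij}(h)$ is the image of a meridian. Conjugation by $S_3$ shows that $T$ does not depend on $(i,j)$. The identities
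$$r_{21}(h)=r_{12}(h^{-1}),\qquad r_{12}(h)\,r_{23}(k)\,r_{12}(h)=r_{13}(hk)$$
show that $T$ is a subgroup. Meridians generate $\pi_1(S^4-F)$, so all the matrix entries lie in $T$. Every loop in $Y'$ can be pushed off $f^{-1}(F)$, so $T=\pi'$.

A tube between meridians with images $r_{12}(h)$ and $r_{12}(1)$ performs surgery on a circle representing $h$. So we can kill any element of $\pi'$. The kernel of $\pi'\to\pi$ is normally generated by finitely many elements. Killing them makes $\pi'=\pi$ and does not change $g_*[Y']$.

The image of $\phi$ contains $r_{13}(h)r_{13}(1)=\mathrm{diag}(h,1,h^{-1})$, which conjugates $r_{12}(1)$ to $r_{12}(h)$. Hence every component of $F$ has a meridian with image $r_{12}(1)$. Tubes between these meridians make $F$ connected. They change $Y'$ only by surgeries on trivial circles.

Finally, suppose that $H_1(\pi;\Z/3)=0$. The matrices $\mathrm{diag}(h,1,h^{-1})$ and their conjugates under $S_3$ generate all diagonal matrices whose entries have product in $[\pi,\pi]$. So these lie in the image of $\phi$.

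Take a small ball about a singular point, and join it to the base point by an arc. The preimage of the ball is simply connected, so the local group has image $uS_3u^{-1}$ for some diagonal matrix $u$. We may multiply $u$ on the right by $\mathrm{diag}(h,h,h)$. Since $H_1(\pi)$ is $3$-divisible, we may thus assume that $u$ lies in the image of $\phi$. After changing the arc, the local group has image $S_3$.

Do this at all singular points, with disjoint arcs. Let $D\subset S^4$ be a regular neighborhood of the balls and arcs. Then $D$ is a ball, and $\phi$ maps $\pi_1(D-F)$ into $S_3$. So every loop in $f^{-1}(D)$ is trivial in $\pi$, and we may assume that $g$ is constant on $f^{-1}(D)$.

Now double the cover over the ball $S^4-\operatorname{int}D$. The result is a simple cover of $S^4$ with smooth branching set. Map it to $K$ by $g$ on one half and by the constant map on the other. It represents $z$. Repeat the earlier steps of the proof, which create no singularities.
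\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
Clearly (3) implies (1). The manifolds $Y$ and $Y\#P$ define the same class in $H_4(\pi)$, so (1) implies (2) by Lemma~\ref{class}.

Assume (2). Then $c_*[Y]$ is represented by a map $S^4\to\SP^3K$. By Lemma~\ref{class} and Propositions~\ref{hprinciple} and~\ref{surgery}, there is a cuspidal cover $Y'$ with fundamental group $\pi$ whose fundamental class has image $c_*[Y]$. Its branching surface is connected, and it is smooth if $H_1(Y;\Z/3)=0$.

By a theorem of Kreck~\cite{Kreck} (see also~\cite{KPT}), two smooth four-manifolds with fundamental group $\pi$ and the same class in $H_4(\pi)$ become diffeomorphic after connected sum with copies of $\CP$ and $\CPb$. Adding further copies to both sides, we see that $Y\#k(\CP\#\CPb)$ is such a stabilization of $Y'$ for all large $k$. These summands are realized by adding unknotted projective planes to the branching surface.
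\end{proof}

\section{Proof of Theorem~\ref{unstable} and an unstable obstruction}\label{unst}

\subsection{Twisted cup products}
We apply the transfer method of Berstein and Edmonds~\cite{BE78} with local coefficients. In place of a vanishing theorem it yields an inequality.

\begin{prop}\label{rank}
Let $f\colon Y\to S^4$ be a three-fold cover, and let $L$ be a complex local system of rank one on $Y$. The pairing
$$\ext^2H^1(Y;L)\times\ext^2H^1(Y;L^{-1})\to\C,\qquad(x\wedge y,\ z\wedge w)\mapsto\langle xyzw,[Y]\rangle,$$
has rank at most $\dim H^2(Y;L)$.
\end{prop}

\begin{proof}
Let $Z\subset Y^3$ be the set of ordered triples whose sum lies in the image of $s_f$, and let $p_1,p_2,p_3\colon Z\to Y$ be the projections. Then $Z/S_3=S^4$, and $p_1$ identifies the quotient of $Z$ by the transposition $(23)$ with $Y$. We use sheaf cohomology. In characteristic zero, the cohomology of a quotient by a finite group is the invariant part of the cohomology upstairs~\cite[Chapter V]{Gro}. A subscript $i$ denotes pull-back by $p_i$.

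Let $u,v\in H^2(Y;\C)$. Since $H^2(S^4)=0$, we have $u_1+u_2+u_3=0$, and likewise for $v$. The class $uv$ is pulled back from $S^4$, so $u_iv_i$ does not depend on $i$. Expanding $u_1v_1=(u_2+u_3)(v_2+v_3)$ gives
\begin{equation}\label{trace}
u_2v_3+u_3v_2=-(uv)_1.
\end{equation}

The holonomy of $L$ is a character of $H_1(Y)=\pi_1(\SP^3Y)$. So the equivariant local system $L_1\otimes L_2\otimes L_3$ is pulled back from $\SP^3Y$, and hence from $S^4$. It is therefore equivariantly trivial. Fix a trivialization, and use the dual one for $L^{-1}$.

For $x,y\in H^1(Y;L)$, the class $x_2y_3+x_3y_2$ now lies in $H^2(Z;L_1^{-1})$ and is invariant under $(23)$. It is the pull-back of a unique class $x\times y\in H^2(Y;L^{-1})$. Define $z\times w\in H^2(Y;L)$ in the same way. By Equation~\ref{trace},
\begin{align*}
(x_2y_3+x_3y_2)(z_2w_3+z_3w_2)&=-(xz)_2(yw)_3-(xz)_3(yw)_2+(xw)_2(yz)_3+(xw)_3(yz)_2\\
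&=(xzyw)_1-(xwyz)_1=-2\,(xyzw)_1.
\end{align*}
Thus $(x\times y)(z\times w)=-2xyzw$, and the pairing factors through $H^2(Y;L)$.
\end{proof}

\subsection{An infinite family of examples}

\begin{proof}[Proof of Theorem~\ref{unstable}]
Put $\zeta=e^{\pi i/3}$ and $\Lambda=\Z[\zeta]^2$. Let $\tau$ act on the torus $\C^2/\Lambda$ as multiplication by $\zeta$. Only finitely many points have non-trivial stabilizer. Remove an invariant family of open balls about them, and let $W$ be the quotient of the remainder by $\langle\tau\rangle\cong\Z/6$. Then $\pi_1(W)=\Lambda\rtimes\langle\tau\rangle$. The boundary components of $W$ are lens spaces, whose groups $C_0=\langle\tau\rangle,C_1,\dots,C_l$ are non-trivial and inject into $\Z/6$. Let $Y_0$ be the double of $W$, and put $\pi=\pi_1(Y_0)$.

We first show that $\kappa(Y_0)=0$. Let $\bar\pi$ be the quotient of $\pi$ by the normal closure of the two copies of $\Lambda$. It is obtained from $\Z/6$ by amalgamating a copy of $\Z\times C_i$ along $C_i$, for each $i\geq1$. The maps $H_3(C_i)\to H_3(\Z\times C_i)$ are injective. By the Mayer--Vietoris sequence, $H_4(\bar\pi)$ is generated by classes from the groups $\Z\times C_i$. These groups have two generators, so $\kappa$ vanishes on $H_4(\bar\pi)$, by the proof of Corollary~\ref{compute}.

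Since $\zeta-1$ is a unit, both copies of $\Lambda$ lie in $[\pi,\pi]$. So $\pi$ and $\bar\pi$ have the same abelianization, and the kernel of the surjection between their Alexander modules is generated by the elements $dv$, for $v$ in the two lattices. On each lattice $d$ is additive and $d(\zeta v)=\tau\,dv$. Hence the kernel is annihilated by $\tau^2-\tau+1$. This element is congruent to $1$ modulo $I$, so the two Alexander modules agree after localization at any ideal $(p,I)$. It follows that $\mathcal H(\pi)\to\mathcal H(\bar\pi)$ is an isomorphism, and that $\kappa(Y_0)=0$.

Let $L$ be the local system on $W$ on which $\tau$ acts by $\zeta$ and $\Lambda$ acts trivially. Extend it to $Y_0$ by doubling. The boundary lens spaces are acyclic for $L^{\pm1}$. Therefore $H^*(Y_0;L^{\pm1})$ is the sum of two copies of $H^*(W;L^{\pm1})=H^*(W,\partial W;L^{\pm1})$. In degrees at most two, these groups are the eigenspaces of $\tau$ on the cohomology of the torus with eigenvalues $\zeta^{\pm1}$.

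In degree two the only eigenvalues are $1$ and $\zeta^{\pm2}$, so $H^2(Y_0;L)=0$. In degree one the two eigenspaces are spanned by $dz_1,dz_2$ and by $d\bar z_1,d\bar z_2$. The product of these four classes is non-zero, so the pairing of Proposition~\ref{rank} is non-zero on $Y_0$.

Let $Y$ be the connected sum of $n$ copies of $Y_0$. By naturality and additivity, $\kappa(Y)=0$. Let $P$ be simply connected, and give $Y\#P$ a local system $L$ which restricts to the one above on each copy of $Y_0$. Classes supported in different summands have zero product, so the pairing on $Y\#P$ has rank at least $n$. On the other hand, $\dim H^2(Y\#P;L)=b_2(P)$. If $Y\#P$ is a three-fold cover of $S^4$, Proposition~\ref{rank} gives $b_2(P)\geq n$.
\end{proof}

\end{document}
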